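\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ur}{\underline\rho}
\newcommand{\um}{\underline\mu}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\Ext}{\mathsf E}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\RT}[1]{(\mathrm{RT}_{#1})}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{On the Muskat limit of stably stratified flows in porous media}
\author{Claude}
\date{Autonomous unpublished manuscript}

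\begin{document}
\begin{abstract}
We justify the Muskat problem as the limit of the incompressible porous medium equation when the width of a stably stratified transition layer tends to zero. The result holds in finite Sobolev regularity, in any dimension, with or without viscosity contrast, and without diffusion or surface tension.

We first prove a well-posedness theorem whose lifespan does not depend on the regularity of the density profile. It covers smooth stratifications, sharp interfaces, and any number of arbitrarily close interfaces. We then show that a layer of width $\eps$ persists for as long as the Muskat solution is regular and stable, and stays within $O(\eps)$ of the interface.

The proofs use isopycnal coordinates, in which stable stratification becomes a one-sided bound on the second vertical derivative of the pressure.
\end{abstract}
\maketitle

\section{Introduction}
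A heterogeneous incompressible fluid moving through a porous medium under gravity obeys
\begin{equation}\label{IPM}
\begin{aligned}
\de_t\rho+U\cdot\nabla_{x,z}\rho&=0,&\qquad \de_t\mu+U\cdot\nabla_{x,z}\mu&=0,\\
\mu U+\nabla_{x,z}P+\rho\,e_z&=0,& \nabla_{x,z}\cdot U&=0 .
\end{aligned}
\end{equation}
Here $(x,z)\in\R^d\times\R$, $\rho$ is the density, $\mu>0$ the viscosity, $P$ the pressure, and $U=(u,w)\in L^2(\R^{d+1})$ the velocity. Gravity and permeability are set to one. For constant $\mu$ this is the incompressible porous medium (IPM) equation.

Suppose that $(\rho,\mu)$ takes constant values $(\rho^+,\mu^+)$ above a graph $z=f(t,x)$ and $(\rho^-,\mu^-)$ below it. Then \eqref{IPM} reduces to the \emph{Muskat problem}
\begin{equation}\label{Muskat}
\de_tf=(w-u\cdot\nabla f)\big|_{z=f}.
\end{equation}
With $\jump\rho=\rho^+-\rho^-$ and $\jump\mu=\mu^+-\mu^-$, the interface is stable when it satisfies the Rayleigh--Taylor condition
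\begin{equation}\label{RTM}
\sup_{t,x}\big(\jump\rho+\jump\mu\,\de_tf\big)<0 .
\end{equation}
Between miscible fluids, such as fresh and salt water, the interface stands for a layer of small width $\eps$ across which $\rho$ and $\mu$ vary continuously.

\emph{The purpose of this paper is to prove that solutions to \eqref{IPM} with such a layer exist on a time interval independent of $\eps$, and converge to the solution to \eqref{Muskat} as $\eps\to0$.}

\subsection{Thin transition layers}
In the layer the density gradient has size $1/\eps$, so the classical local theory gives a lifespan of order $\eps$ at best. Moreover, the tangential velocity jumps across a tilted interface. The layer therefore carries a shear of size $1/\eps$, which acts on all its internal modes. The parabolic smoothing of \eqref{Muskat} concerns the motion of the layer as a whole, and gives no uniform control of these modes.

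\subsection{Results on the porous medium equation and the Muskat problem}
Local existence of smooth solutions to the IPM equation is proved in \cite{CGO}, and the stability of strictly monotone smooth stratifications in \cite{Elgindi,CCL}. The stable Muskat problem is well posed in Sobolev spaces \cite{CG07,CCG}, and in fact in $H^\sigma$ for every $\sigma>1+d/2$ \cite{NP}. In the unstable regime it is ill-posed \cite{CG07}. Several interfaces at a fixed positive distance from each other are treated in \cite{CG10,BM}.

The closest result we know is due to Castro and Zou \cite{CZ}. For two interfaces in the plane and equal viscosities, they obtain a lifespan independent of the gap, in spaces of analytic functions. Analyticity is also assumed in the desingularization of vortex sheets in \cite{BP} and of SQG fronts in \cite{FR}. It is assumed again in \cite{CFG}, where level-set coordinates are used for a relaxation of the unstable Muskat problem. To our knowledge, neither a lifespan uniform in the width of the layer nor the convergence of such solutions to \eqref{Muskat} was known in finite regularity.

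Our method comes from the work of Bianchini and Duch\^ene \cite{BD} on the hydrostatic Euler equations. They observed that in isopycnal coordinates advection is purely horizontal, so that horizontal and vertical regularity decouple, and that stable stratification yields a symmetric structure. Their estimates close thanks to the thickness diffusivity of Gent and McWilliams \cite{GM}. With this diffusivity, the sharp stratification limit of the hydrostatic equations was justified in \cite{ABD}. For the Euler equations without it, Kelvin--Helmholtz instabilities stand in the way; see the numerical study \cite{Fradin}. We show that under Darcy's law the estimates close with no diffusivity, uniformly in the stratification.

\subsection{Plan of the paper}
Section~\ref{S.main} rewrites \eqref{IPM} in isopycnal coordinates and states the results. Section~\ref{S.ell} contains the elliptic estimates. Theorem~\ref{T.wp} is proved in Section~\ref{S.wp} and Theorem~\ref{T.cv} in Section~\ref{S.cv}. The Appendix lists the standard inequalities that we use.

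\section{Main results}\label{S.main}

\subsection{The model in isopycnal coordinates}\label{S.iso}
We foliate $\R^{d+1}$ by material graphs
\[
z=r+\zeta(t,x,r),\qquad r\in\R,\qquad h:=1+\de_r\zeta>0,
\]
on which $\rho=\ur(r)$ and $\mu=\um(r)$. A \emph{profile} is a pair $(\ur,\um)$ of functions of bounded variation such that
\[
|\ur|\le K,\qquad K^{-1}\le\um\le K .
\]
The number $K$ is fixed throughout, and no constant depends on any other feature of the profile. The label $r$ is not the density: the profile may jump, or be constant on intervals.

We regard $u,w,P$ as functions of $(t,x,r)$, and write $\nabla=\nabla_x$, $D=(\nabla,\de_r)$ and $\Div=D\,\cdot$. Set
\[
Z=(q,W):=(hu,\;w-u\cdot\nabla\zeta),\qquad \Pi:=P+\int_0^r\ur .
\]
Define the symmetric matrix $B=B(D\zeta)$ by
\begin{equation}\label{defB}
BZ=(u+w\nabla\zeta,\;hw),\qquad\text{so that}\qquad Z\cdot BZ=h|U|^2 .
\end{equation}
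By the chain rule, \eqref{IPM} becomes
\begin{gather}
\de_t\zeta=W,\label{evol}\\
\Div Z=0,\qquad \um BZ+D\Pi+\ur D\zeta=0,\qquad Z\in L^2(\R^{d+1}).\label{Darcy}
\end{gather}
Equation \eqref{Darcy} determines $Z$ and $D\Pi$ from $\zeta$ (Lemma~\ref{L.ell}), so \eqref{evol} is a closed equation for $\zeta$.

Conversely, for the solutions considered below, $r$ is a Lipschitz function of $(t,x,z)$ transported by the bounded divergence-free field $U$. Hence $\ur(r)$ and $\um(r)$ solve \eqref{IPM} in the sense of distributions, as one sees by mollifying the profile in the transport equations.

The Eulerian fields $U$ and $\nabla_{x,z}P$ depend only on the Eulerian fields $\rho$ and $\mu$, and not on the foliation. Indeed, if $U'$ is the difference of two velocities, then $U'$ is divergence-free and $\mu U'$ is a gradient, so $\int\mu|U'|^2=0$.

\subsection{Our main results}
We use the norms
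\[
\|\phi\|_k=\|\phi\|_{L^2_rH^k_x},\qquad |\phi|_k=\|\phi\|_{L^\infty_rH^k_x},\qquad
\|\phi\|_{H^{k,1}}=\|\phi\|_k+\|\de_r\phi\|_{k-1},
\]
and fix
\[
m=\lfloor d/2\rfloor+2,\qquad s_0=m+3 .
\]
A function $\zeta(x,r)$ is \emph{admissible} if $h>0$ and
\[
\cN(\zeta):=\|\zeta\|_{H^{s_0,1}}+|\de_r\zeta|_m+\|1/h\|_{L^\infty}<\infty .
\]
A \emph{solution} on $[0,T]$ is a function $\zeta\in C([0,T];H^{1,1})$, admissible at each time with $\sup_t\cN(\zeta(t))<\infty$, which satisfies \eqref{evol}--\eqref{Darcy}.

For $c\ge0$, we say that $\zeta$ satisfies $\RT c$ if, for every $x$,
\[
\ur'+W(x,\cdot)\,\um'\le-c\,|\um'|\qquad\text{as measures on }\R .
\]
For constant viscosity this only says that $\ur$ is non-increasing. For a single jump it corresponds to \eqref{RTM}.

\begin{theorem}\label{T.wp}
Let $N_0,c>0$. There exist $T,N_1>0$, depending only on $d,K,N_0,c$, with the following property. For any profile, and any admissible $\zeta_0$ satisfying $\cN(\zeta_0)\le N_0$ and $\RT c$, there is a unique solution $\zeta$ on $[0,T]$ with $\zeta(0)=\zeta_0$. For all $t\in[0,T]$ it satisfies $\RT{c/2}$, $\cN(\zeta(t))\le N_1$, and
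\begin{equation}\label{persist}
\|\zeta(t)\|_{H^{s,1}}\le C(s,N_1)\|\zeta_0\|_{H^{s,1}}\qquad\text{for every integer }s\ge s_0 .
\end{equation}
If $\tilde\zeta$ is a solution on $[0,T]$ for a profile $(\tilde\ur,\tilde\um)$, with $\cN(\tilde\zeta(t))\le N_2$, then
\begin{equation}\label{stab}
\sup_{[0,T]}\|\zeta-\tilde\zeta\|_{H^{1,1}}\le C(N_1,N_2)\Big(\|\zeta_0-\tilde\zeta(0)\|_{H^{1,1}}+\|(\ur-\tilde\ur,\um-\tilde\um)\|_{L^2(\R)}\Big).
\end{equation}
\end{theorem}

For step profiles we obtain a Sobolev counterpart of the result of \cite{CZ}, for any number of interfaces.

\begin{corollary}\label{C.multi}
Let $\mu=1$ and $r_1<\dots<r_n\le r_1+1$. Consider initial interfaces $z=r_i+f_i(x)$ separating constant densities which decrease upwards and are bounded by $K$. Set $g_i=(f_{i+1}-f_i)/(r_{i+1}-r_i)$, and assume
\[
\|f_i\|_{H^{s_0}}\le M,\qquad\|g_i\|_{H^{s_0-1}}\le M,\qquad 1+g_i\ge1/M .
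\]
Then the multiphase Muskat problem has a solution on an interval $[0,T]$ on which the $f_i$ are bounded by $C$ in $H^{s_0-1/2}$ and the $i$th gap is at least $(r_{i+1}-r_i)/C$. The constants $T$ and $C$ depend only on $d,K,M$.
\end{corollary}

We turn to the sharp stratification limit. Let $\chi^\eps$ be any non-decreasing function equal to $0$ for $r<-\eps$ and to $1$ for $r>\eps$. Set
\begin{equation}\label{profeps}
(\ur^\eps,\um^\eps)=(\rho^-,\mu^-)+\chi^\eps\,(\jump\rho,\jump\mu),
\end{equation}
with $K$ large enough for these to be profiles. A \emph{layer} is a family of ordered graphs $z=r+\zeta^\eps(x,r)$, $|r|\le\eps$. It defines Eulerian fields $(\rho^\eps,\mu^\eps)$, equal to \eqref{profeps} on the graph with label $r$, to $(\rho^+,\mu^+)$ above the layer, and to $(\rho^-,\mu^-)$ below it.

\begin{theorem}\label{T.cv}
Let $s=s_0+1$ and $T,M>0$. Let $f\in C([0,T];H^s(\R^d))$ solve \eqref{Muskat} and satisfy \eqref{RTM}. There exist $\eps_0,C>0$, independent of $\chi^\eps$, such that the following holds for $0<\eps\le\eps_0$. Let $\zeta_0^\eps$ be a layer with
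\[
\zeta_0^\eps(\cdot,0)=f(0),\qquad \esssup_{|r|\le\eps}\|\de_r\zeta^\eps_0\|_{H^s}\le M,\qquad 1+\de_r\zeta_0^\eps\ge1/M .
\]
Then \eqref{IPM} has a solution on the whole interval $[0,T]$ given by a layer $\zeta^\eps(t)$ with $\zeta^\eps(0)=\zeta^\eps_0$. For $t\in[0,T]$ and $|r|\le\eps$,
\[
C^{-1}\le1+\de_r\zeta^\eps\le C,\qquad\|\zeta^\eps(t,\cdot,r)\|_{H^{s-1/2}}\le C,\qquad
\|\zeta^\eps(t,\cdot,r)-f(t)\|_{H^{1/2}}\le C\eps .
\]
If $\chi^\eps$ is Lipschitz, then $\rho^\eps,\mu^\eps,U^\eps$ are Lipschitz in space, with constant $C(1+\|(\chi^\eps)'\|_{L^\infty})$.
\end{theorem}

The basic example is $\rho^\eps(0,x,z)=\rho^-+\jump\rho\,\chi\big((z-f(0,x))/\eps\big)$. No smallness is required of $f$, and smooth data give smooth solutions (Remark~\ref{R.smooth}). We make no claim about uniqueness among general weak solutions to \eqref{IPM}, and we have not tried to lower $s_0$.

\subsection{Strategy of the proofs}
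As in \cite{BD}, we differentiate along the leaves. These derivatives commute with the profile, however rough it is. The energy space $H^{s,1}$ contains only $s-1$ horizontal derivatives of the thickness $h$, whereas the equations differentiated $s$ times involve $s$ of them. This is the loss that diffusivity compensates in \cite{BD}.

Here we complete the top-order unknown $\dot\zeta=\de_x^\alpha\zeta$ into a divergence-free field $(n,\dot\zeta)$, and test the differentiated Darcy law against it. The pressure drops out. The terms of size $1/\eps$, which come from both the stratification and the shear, combine into $\int(\de_r\theta)\dot\zeta^2$, where $\theta=\um w+\ur=-\de_zP$. The identity
\begin{equation}\label{theta}
\theta=\frac{\ur+\um W-\nabla\Pi\cdot\nabla\zeta}{1+|\nabla\zeta|^2}
\end{equation}
shows that the singular part of $\de_r\theta$ is non-positive under $\RT0$.

The field $(n,\dot\zeta)$ plays the role of a Lagrangian displacement, a classical device \cite{FrR}. The favorable sign is analogous to the Taylor sign in free-boundary problems \cite{CL}, and the use of tangential regularity goes back to vortex patches \cite{Chemin}. Thickness diffusivity serves only to construct approximate solutions.

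For Theorem~\ref{T.cv} we argue by consistency and stability, again following \cite{BD}. Cutting out the layer and gluing the two sides gives a solution to the Muskat problem up to an $O(\eps)$ force. Leaves far from the layer may overturn before time $T$, so we replace them at finitely many times.

\subsection{Notation and conventions}
We write $a\lesssim b$ for $a\le Cb$, where $C$ depends only on $d$, $K$, the order of differentiation, and the bounds assumed in the current statement. We set $\Lambda=(1-\Delta)^{1/2}$, where $\Delta=\Delta_x$. Multi-indices are horizontal, and $[\de^\alpha;a,b]=\de^\alpha(ab)-a\,\de^\alpha b-b\,\de^\alpha a$. Integrals without a specified domain are over $(x,r)\in\R^{d+1}$. Since $m>1+d/2$, we have $H^m\subset W^{1,\infty}$.

\section{The pressure reconstruction}\label{S.ell}
In this section $\zeta$ is admissible and $\cN(\zeta)\le N$. By \eqref{trace} we have $|D\zeta|_m\lesssim1$. Hence $D\zeta$, $\nabla D\zeta$, $B$, $\nabla B$ and $B^{-1}$ are bounded.

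\begin{lemma}\label{L.ell}
For $F\in L^2$ there is a unique pair $(Z,D\Pi)\in L^2$ such that $\Div Z=0$ and $\um BZ+D\Pi=F$. It satisfies
\begin{align}
\|(Z,D\Pi)\|_j&\lesssim\|F\|_j&&(0\le j\le m),\label{ella}\\
|(Z,D\Pi)|_j&\lesssim|F|_j+\|(Z,D\Pi)\|_{j+1}&&(0\le j\le m),\label{ellb}\\
\|(Z,D\Pi)\|_j&\lesssim\|F\|_j+\|D\zeta\|_j\big(\|F\|_m+|F|_{m-1}\big)&&(j>m).\label{ellc}
\end{align}
\end{lemma}
\begin{proof}
The divergence-free fields form a closed subspace of $L^2$, whose orthogonal complement consists of the square-integrable gradients. The Lax--Milgram lemma on this subspace gives existence, uniqueness and \eqref{ella} for $j=0$.

The pair $(\de^\alpha Z,D\de^\alpha\Pi)$ solves the same problem with right-hand side $\de^\alpha F-\um[\de^\alpha,B]Z$; this is justified by difference quotients. For $|\alpha|=j\le m$, \eqref{low} bounds the commutator by $C\|Z\|_{j-1}$. Induction gives \eqref{ella}.

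Since $\de_rW=-\nabla\cdot q$ and $\de_r\nabla\Pi=\nabla\de_r\Pi$, \eqref{trace} gives $|(W,\nabla\Pi)|_j\lesssim\|(Z,D\Pi)\|_{j+1}$. The other components are recovered algebraically. With $F=(F',F'')\in\R^d\times\R$,
\[
(I+\nabla\zeta\otimes\nabla\zeta)u=\um^{-1}(F'-\nabla\Pi)-W\nabla\zeta,\qquad q=hu,\qquad\de_r\Pi=F''-\um h(W+u\cdot\nabla\zeta).
\]
Together with \eqref{low}, this proves \eqref{ellb}. In particular $\|Z\|_{L^\infty}\lesssim|F|_{m-1}+\|F\|_m$.

For $j>m$, \eqref{comm} bounds the commutator by $C(\|Z\|_{j-1}+\|D\zeta\|_j\|Z\|_{L^\infty})$. Induction gives \eqref{ellc}.
\end{proof}

\begin{corollary}\label{C.ell}
Let $(Z,D\Pi)$ solve \eqref{Darcy}, and set $\cT=(W,\nabla\Pi,\nabla\zeta)$. Then, for all $j\ge0$,
\begin{gather}
\|(Z,D\Pi,U)\|_j\lesssim\|D\zeta\|_j,\qquad|(Z,D\Pi)|_m+|U|_{m+1}\lesssim1,\label{Ubound}\\
\|\cT\|_{m+2}+\|\de_r\cT\|_{m+1}\lesssim1,\qquad
\|U(\cdot,r)\|_{H^{m+1}}\le\Gamma\big(\|\cT(\cdot,r)\|_{H^{m+1}}\big),\label{Tbound}
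\end{gather}
where $\Gamma$ is an increasing function depending only on $d$ and $K$. If $\RT0$ holds, then $\theta=\um w+\ur$ satisfies
\begin{equation}\label{onesided}
\de_r\theta\le C(N)\qquad\text{in the sense of distributions.}
\end{equation}
\end{corollary}
\begin{proof}
Lemma~\ref{L.ell} with $F=-\ur D\zeta$ gives the bounds on $Z$ and $D\Pi$. The bound on $\|U\|_j$ follows from $u=q/h$, $w=W+u\cdot\nabla\zeta$ and \eqref{Moser}. The first inequality in \eqref{Tbound} is a consequence of the case $j=m+2$.

The horizontal components of \eqref{Darcy} read $\um u=-\nabla\Pi-\theta\nabla\zeta$. Inserting this in $\um W=\theta-\ur-\um u\cdot\nabla\zeta$ gives \eqref{theta}. Therefore
\begin{equation}\label{Uformula}
\um w=\frac{\um W-\nabla\Pi\cdot\nabla\zeta-\ur|\nabla\zeta|^2}{1+|\nabla\zeta|^2},\qquad
\um u=-\nabla\Pi-(\um w+\ur)\nabla\zeta .
\end{equation}
These formulas do not involve $h$. They give the second inequality in \eqref{Tbound}, and then $|U|_{m+1}\lesssim1$ by \eqref{trace}.

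Finally, $\de_r\cT=(-\nabla\cdot q,\nabla\de_r\Pi,\nabla h)$ is bounded, by \eqref{Ubound}. Differentiating \eqref{theta} thus gives
\[
\de_r\theta=\frac{\ur'+W\um'}{1+|\nabla\zeta|^2}+\text{a function bounded by }C(N),
\]
which proves \eqref{onesided}.
\end{proof}

When two states are compared, $\delta$ placed before a quantity denotes the difference, as in $\delta\zeta=\zeta-\tilde\zeta$. We write $\tilde B=B(D\tilde\zeta)$, and $\tilde U$ is obtained from $\tilde Z$ and $\tilde\zeta$ as in Section~\ref{S.iso}. We also set
\[
\|\zeta\|_{\cX_k}=\|\zeta\|_{H^{k,1}}+|\de_r\zeta|_m .
\]

\begin{lemma}\label{L.diff}
Let $(Z,D\Pi)$ solve \eqref{Darcy}.
\begin{enumerate}
\item[(i)] Assume that $\tilde h>0$, $\|(D\tilde\zeta,1/\tilde h,\tilde Z)\|_{L^\infty}\le N$, $(\tilde Z,D\tilde\Pi)\in L^2$, and
\begin{equation}\label{approxDarcy}
\Div\tilde Z=0,\qquad\um\tilde B\tilde Z+D\tilde\Pi+\ur D\tilde\zeta=F .
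\end{equation}
Then $\|(\delta Z,D\delta\Pi,\delta U)\|_0\lesssim\|D\delta\zeta\|_0+\|F\|_0$.
\item[(ii)] If $\cN(\tilde\zeta)\le N$ and $(\tilde Z,D\tilde\Pi)$ solves \eqref{Darcy} for $\tilde\zeta$ and another profile, then \eqref{approxDarcy} holds with $\|F\|_1\lesssim\|(\delta\ur,\delta\um)\|_{L^2}$. Moreover, with $\vartheta=1/(2m+4)$,
\begin{equation}\label{holder}
|\delta\cT|_{m+1}\lesssim\big(\|D\delta\zeta\|_0+\|(\delta\ur,\delta\um)\|_{L^2}\big)^\vartheta .
\end{equation}
\item[(iii)] For a fixed profile and $k\ge s_0$, the map $\zeta\mapsto Z$ is Lipschitz from $\cX_k$ to $L^2_rH^{k-1}_x\cap L^\infty_rH^m_x$ on bounded sets where $h$ has a positive lower bound.
\end{enumerate}
\end{lemma}
\begin{proof}
The difference is divergence-free and solves
\[
\um B\,\delta Z+D\delta\Pi=-\ur D\delta\zeta-\um(B-\tilde B)\tilde Z-F .
\]
Statement (i) follows from \eqref{ella}. Statement (iii) follows from \eqref{ellb}--\eqref{ellc}, because $L^2_rH^{k-1}_x\cap L^\infty_rH^m_x$ is an algebra.

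In (ii), $F=\delta\um\,\tilde B\tilde Z+\delta\ur\,D\tilde\zeta$, which is estimated by \eqref{Ubound}. By \eqref{trace}, \eqref{Tbound} and interpolation,
$|\delta\cT|_{m+1}^2\lesssim\|\delta\cT\|_{m+1}\lesssim\|\delta\cT\|_0^{1/(m+2)}$. We conclude with (i).
\end{proof}

\section{The stratified system}\label{S.wp}
For $\kappa\in[0,1]$ we consider the system with thickness diffusivity,
\begin{equation}\label{reg}
\de_t\zeta=W+\kappa\Delta\zeta ,
\end{equation}
where $W$ is still given by \eqref{Darcy}. Differentiating in $r$ gives
\begin{equation}\label{heq}
\de_th+\nabla\cdot(hu)=\kappa\Delta h .
\end{equation}
For fixed $r$, this is a transport-diffusion equation in $x$. The usual $H^m$ estimate and the minimum principle give, uniformly in $\kappa$ and for almost every $r$,
\begin{equation}\label{hest}
1+\|\de_r\zeta(t)\|_{H^m_x}\le\big(1+\|\de_r\zeta(0)\|_{H^m_x}\big)e^{I},\qquad
\|1/h(t)\|_{L^\infty_x}\le\|1/h(0)\|_{L^\infty_x}\,e^{I},
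\end{equation}
where $I=C_d\int_0^t\|u(\tau,\cdot,r)\|_{H^{m+1}}\,d\tau$.

\subsection{Well-posedness of the regularized system}
\begin{proposition}\label{P.reg}
Let $\kappa>0$ and $k\ge s_0$. Let $\zeta_0\in\cX_k$ be admissible, with $|\de_r\zeta_0|_{m+1/2}<\infty$. Then \eqref{reg} has a maximal admissible solution $\zeta\in C([0,T^*);\cX_k)$. If $T^*<\infty$, then $\cN(\zeta(t))$ is unbounded on $[0,T^*)$.
\end{proposition}
\begin{proof}
Since $\de_rW=-\nabla\cdot q$, the heat semigroup satisfies
\[
\|e^{\kappa t\Delta}W\|_{\cX_k}\lesssim\big(1+(\kappa t)^{-1/2}\big)\big(\|Z\|_{k-1}+|Z|_m\big),\qquad
|e^{\kappa t\Delta}\de_rW|_{m+1/2}\lesssim\big(1+(\kappa t)^{-3/4}\big)|Z|_m .
\]
It also preserves lower bounds on $h$. By Lemma~\ref{L.diff}(iii), the Duhamel formula is a contraction for a time depending only on $\kappa$, $\|\zeta_0\|_{\cX_k}$ and $\inf h(0)$. The second inequality shows that $|\de_r\zeta|_{m+1/2}$ stays finite. This ensures time continuity in $\cX_k$ and allows the construction to be restarted.

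As long as $\cN(\zeta)$ is bounded, \eqref{Ubound} gives $\|Z\|_{k-1}+|Z|_m\lesssim1+\|\zeta\|_{\cX_k}$. The singular Gronwall lemma then bounds $\|\zeta\|_{\cX_k}$, and the solution can be continued.
\end{proof}

\subsection{Quasilinearization}
Both the derivatives of a solution and the differences of two solutions will satisfy the linear system
\begin{equation}\label{lin}
\begin{aligned}
\de_t\dot\zeta+u\cdot\nabla\dot\zeta+\dot u\cdot\nabla\zeta-\dot w&=\kappa\Delta\dot\zeta+R_1,\\
\de_t\de_r\dot\zeta+\nabla\cdot\big(u\,\de_r\dot\zeta+h\dot u+R_2\big)&=\kappa\Delta\de_r\dot\zeta,\\
\um\,(\dot u+\dot w\nabla\zeta,\;h\dot w)+\theta D\dot\zeta+D\dot\Pi&=R_3 .
\end{aligned}
\end{equation}
We write $R=(R_1,R_2,R_3)$.

\begin{lemma}\label{L.quasi}
Let $s\ge s_0$, and let $\zeta\in C([0,T];\cX_{s+2})$ solve \eqref{reg} with $\cN(\zeta(t))\le N$. For $1\le|\alpha|\le s$, the functions $(\dot\zeta,\dot u,\dot w,\dot\Pi)=\de^\alpha(\zeta,u,w,\Pi)$ solve \eqref{lin} with $\|R\|_0\lesssim\|D\zeta\|_{s-1}$.
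\end{lemma}
\begin{proof}
Apply $\de^\alpha$ to \eqref{reg}, \eqref{heq} and \eqref{Darcy}, using \eqref{defB}. The profile commutes with $\de^\alpha$, and we find
\[
R_1=-[\de^\alpha;u,\nabla\zeta],\qquad R_2=[\de^\alpha;\de_r\zeta,u],\qquad R_3=-\um\,[\de^\alpha;w,D\zeta].
\]
Since $\nabla U$ and $\nabla D\zeta$ are bounded, \eqref{comm} gives $\|R\|_0\lesssim\|U\|_{s-1}+\|D\zeta\|_{s-1}$. We conclude with \eqref{Ubound}.
\end{proof}

\subsection{A priori energy estimates}
The next lemma is the main step of the paper.

\begin{lemma}\label{L.energy}
Let $\kappa\in[0,1]$. Let $\zeta$ solve \eqref{reg} on $[0,T]$ and satisfy, at all times, $\RT0$, $\cN(\zeta)\le N$ and $\|(D\zeta,1/h)\|_{L^\infty}\le L$. Let \eqref{lin} hold with
\[
\dot\zeta,\ \de_r\dot\zeta,\ \dot u,\ R_2\in L^\infty_tL^2_rH^1_x,\qquad\dot w,\ D\dot\Pi,\ R_1,\ R_3\in L^\infty_tL^2,
\]
and assume that $\de_r\dot\zeta(0)=-\nabla\cdot n_0$ for some $n_0\in L^2_rH^1_x$. Then
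\[
\|\dot\zeta(t)\|_0+\|\de_r\dot\zeta(t)\|_{-1}\le C_0(L)\,e^{C_1(N)t}\Big(\|\dot\zeta(0)\|_0+\|n_0\|_0+\int_0^t\|R\|_0\,d\tau\Big).
\]
\end{lemma}
\begin{proof}
\emph{The displacement field.} For almost every $r$, let $n$ solve the linear equation
\[
\de_tn+(u\cdot\nabla)n+n\,\nabla\cdot u-(n\cdot\nabla)u=\kappa\Delta n+h\dot u+R_2,\qquad n(0)=n_0 .
\]
By \eqref{Ubound}, $u$ is bounded in $W^{2,\infty}_x$, so $n\in L^\infty_tL^2_rH^1_x$. Take the divergence and add the second equation of \eqref{lin}. We find that $\sigma=\nabla\cdot n+\de_r\dot\zeta$ solves $\de_t\sigma+\nabla\cdot(u\sigma)=\kappa\Delta\sigma$ with zero data. Hence $\sigma=0$, that is,
\begin{equation}\label{divY}
\Div Y=0,\qquad Y:=(n,\dot\zeta).
\end{equation}
Set $\xi=n/h$ and $\Xi=(\xi,\dot\zeta+\xi\cdot\nabla\zeta)$. We use the energy
\[
\mathcal E=\int\um\,Y\cdot BY=\int\um h|\Xi|^2,
\]
which is equivalent to $\|Y\|_0^2$ with constants depending on $L$ and $K$. The computations below are justified by mollifying in $x$.

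\emph{The case $\kappa=0$.} Let $D_t=\de_t+u\cdot\nabla$. We have $D_th=-h\nabla\cdot u$ and $D_t\de_j\zeta=\de_jw-\de_ju\cdot\nabla\zeta$. With the equations for $n$ and $\dot\zeta$, this gives
\[
D_t\Xi=(\dot u,\dot w)+(\xi\cdot\nabla)U+\big(R_2/h,\;R_1+R_2\cdot\nabla\zeta/h\big).
\]
Only horizontal derivatives of $U$ appear, and they are bounded. By \eqref{heq},
\[
\tfrac12\mathcal E'=\int\um h\,\Xi\cdot D_t\Xi\le\int\um h\,\Xi\cdot(\dot u,\dot w)+C(N)\|Y\|_0^2+C(L)\|Y\|_0\|R\|_0 .
\]
The last equation of \eqref{lin} gives
\[
\int\um h\,\Xi\cdot(\dot u,\dot w)=\int\um\,Y\cdot(\dot u+\dot w\nabla\zeta,\;h\dot w)=\int Y\cdot R_3-\int Y\cdot D\dot\Pi-\int\theta\,Y\cdot D\dot\zeta .
\]
The pressure term vanishes by \eqref{divY}. In the last term we integrate by parts in $x$, using $\nabla\theta=\um\nabla w$ and $\nabla\cdot n=-\de_r\dot\zeta$:
\[
-\int\theta\big(n\cdot\nabla\dot\zeta+\dot\zeta\,\de_r\dot\zeta\big)=\int\um\,\dot\zeta\,n\cdot\nabla w-\int\theta\,\de_r(\dot\zeta^2).
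\]
For almost every $x$, the function $\dot\zeta^2(x,\cdot)$ is non-negative and belongs to $W^{1,1}(\R)$, and $\theta$ is bounded. So \eqref{onesided} gives $-\int\theta\,\de_r(\dot\zeta^2)\le C(N)\|\dot\zeta\|_0^2$. Altogether,
\begin{equation}\label{dE}
\mathcal E'\le C(N)\,\mathcal E+C(L)\,\mathcal E^{1/2}\|R\|_0 .
\end{equation}

\emph{The case $\kappa>0$.} The time derivatives of $Y$ and $D\zeta$ contain the additional terms $\kappa\Delta Y$ and $\kappa\Delta D\zeta$. Their contribution to $\mathcal E'$ is
\[
2\kappa\int\um\,Y\cdot B\Delta Y+\kappa\int\um\,Y\cdot B'(D\zeta)[\Delta D\zeta]\,Y .
\]
Integrate by parts once in $x$, and recall that $\nabla D\zeta$ is bounded. This contribution is at most
\[
-\frac{\kappa}{C(L)}\|\nabla Y\|_0^2+\kappa\,C(N)\|Y\|_0\big(\|Y\|_0+\|\nabla Y\|_0\big)\le C(N)\|Y\|_0^2,
\]
so \eqref{dE} still holds.

The lemma follows from Gronwall's inequality and $\|\de_r\dot\zeta\|_{-1}\le\|n\|_0$.
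\end{proof}

\begin{proposition}\label{P.high}
Let $\zeta$ satisfy the assumptions of Lemmas~\ref{L.quasi} and~\ref{L.energy}, with $T\le1$. Then
\[
\|\zeta(t)\|_{H^{s,1}}\le C_0(s,L)\,e^{C_1(s,N)t}\,\|\zeta(0)\|_{H^{s,1}} .
\]
\end{proposition}
\begin{proof}
For $1\le|\alpha|\le s$, write $\de^\alpha=\de_j\de^\beta$ and apply Lemma~\ref{L.energy} with $n_0=-e_j\de^\beta\de_r\zeta(0)$. This bounds $\|\nabla\zeta\|_{s-1}+\|\nabla\de_r\zeta\|_{s-2}$. Duhamel's formula for \eqref{reg} and \eqref{heq} gives
\begin{equation}\label{lowest}
\|\zeta(t)\|_0+\|\de_r\zeta(t)\|_{-1}\le\|\zeta(0)\|_0+\|\de_r\zeta(0)\|_{-1}+2\int_0^t\|Z\|_0\,d\tau .
\end{equation}
Together these quantities control $y=\|\zeta\|_{H^{s,1}}$. By Lemma~\ref{L.quasi} and \eqref{Ubound},
\[
y(t)\le C_0(s,L)e^{C_1t}\Big(y(0)+C_1\int_0^ty\,d\tau\Big),\qquad C_1=C_1(s,N).
\]
Gronwall's inequality concludes, since we may assume $L\le C(N)$.
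\end{proof}

\begin{proposition}\label{P.stab}
Let $\kappa$ and $\zeta$ be as in Lemma~\ref{L.energy}. Let $(\tilde\zeta,\tilde Z,\tilde\Pi)$ satisfy \eqref{approxDarcy} and
\[
\de_t\tilde\zeta=\tilde W+\kappa\Delta\tilde\zeta+G,\qquad G\in L^\infty_tH^{2,1}.
\]
Assume that $\tilde h>0$ and that, at all times,
\begin{equation}\label{tildebound}
\|\tilde\zeta\|_{H^{3,1}}+\|(\tilde Z,D\tilde\Pi)\|_2+\|(D\tilde\zeta,\tilde Z,\nabla D\tilde\zeta,\nabla\tilde Z,1/\tilde h)\|_{L^\infty}\le N .
\end{equation}
Then
\[
\sup_{[0,T]}\|\delta\zeta\|_{H^{1,1}}\le C(N,T)\Big(\|\delta\zeta(0)\|_{H^{1,1}}+\int_0^T\big(\|F\|_1+\|G\|_{H^{1,1}}\big)\,dt\Big).
\]
\end{proposition}
\begin{proof}
Apply $\de_j$ to both systems and subtract. Then $\de_j(\delta\zeta,\delta u,\delta w,\delta\Pi)$ solves \eqref{lin} with
\begin{align*}
R_1&=-\delta u\cdot\nabla\de_j\tilde\zeta-\de_j\tilde u\cdot\nabla\delta\zeta-\de_jG,\\
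R_2&=\delta u\,\de_j\de_r\tilde\zeta+\de_r\delta\zeta\,\de_j\tilde u+e_j\de_rG,\\
R_3&=-\um\big(\de_j\tilde w\,D\delta\zeta+\delta w\,D\de_j\tilde\zeta\big)-\de_jF .
\end{align*}
The regularity required in Lemma~\ref{L.energy} follows from \eqref{tildebound}. By Lemma~\ref{L.diff}(i),
\[
\|R\|_0+\|\delta Z\|_0\lesssim\|\delta\zeta\|_{H^{1,1}}+\|F\|_1+\|G\|_{H^{1,1}} .
\]
Lemma~\ref{L.energy} with $n_0=-e_j\de_r\delta\zeta(0)$ bounds $\|\nabla\delta\zeta\|_0+\|\nabla\de_r\delta\zeta\|_{-1}$. The analogue of \eqref{lowest}, with source $\delta W-G$, bounds $\|\delta\zeta\|_0+\|\de_r\delta\zeta\|_{-1}$. Since $\|\phi\|_0^2=\|\phi\|_{-1}^2+\|\nabla\phi\|_{-1}^2$, Gronwall's inequality gives the result.
\end{proof}

\subsection{Uniform existence; proof of Theorem~\ref{T.wp}}
Let $\kappa>0$, and let $\zeta^\kappa$ be the solution of Proposition~\ref{P.reg} with data $e^{\kappa\Delta}\zeta_0$. These data belong to every $\cX_k$ and satisfy $\cN\le N_0$. By the continuation criterion, the maximal time does not depend on $k$.

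Let $N_1>N_0$, to be chosen. Consider an interval $[0,T']\subset[0,1]$ on which $\cN(\zeta^\kappa)\le N_1$.

By \eqref{reg} and \eqref{Ubound}, $\|\zeta^\kappa(t)-\zeta_0\|_{H^{1,1}}\le C(N_1)(t+\kappa)$. By \eqref{holder}, the corresponding functions $W$ differ by at most $C(N_1)(t+\kappa)^\vartheta$ in $L^\infty$. Hence $\RT{c/2}$ holds if $T'$ and $\kappa$ are small in terms of $N_1$ and $c$.

Next we use \eqref{hest}, \eqref{Ubound} and
\[
\|\nabla\zeta^\kappa(t)\|_{L^\infty}\le\|\nabla\zeta_0\|_{L^\infty}+\int_0^t\|\nabla W\|_{L^\infty}\,d\tau .
\]
If $T'$ is small in terms of $N_1$, they give
\[
|\de_r\zeta^\kappa|_m+\|(D\zeta^\kappa,1/h^\kappa)\|_{L^\infty}\le L,
\]
where $L$ depends on $N_0$ but not on $N_1$. For such small $T'$, Proposition~\ref{P.high} with $s=s_0$ gives
\[
\cN(\zeta^\kappa(t))\le2C_0(s_0,L)N_0+2L .
\]
We choose $N_1$ to be twice the right-hand side (and larger than $N_0$). We then choose $T$ so small that the above restrictions hold for $T'\le T$. Since $\cN(\zeta^\kappa(t))$ is continuous, $\zeta^\kappa$ exists on $[0,T]$ for all small $\kappa$, and satisfies $\cN\le N_1$ and $\RT{c/2}$ there. Proposition~\ref{P.high} gives \eqref{persist} for $\zeta^\kappa$.

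Apply Proposition~\ref{P.stab} to $\zeta^\kappa$ and $\zeta^{\tilde\kappa}$, with $F=0$ and $G=(\tilde\kappa-\kappa)\Delta\zeta^{\tilde\kappa}$. It shows that $\zeta^\kappa$ is a Cauchy family in $C([0,T];H^{1,1})$ as $\kappa\to0$. The bounds pass to the limit at each time by lower semicontinuity. By Lemma~\ref{L.diff}, $Z$ converges in $L^2$ and $W$ converges uniformly. The limit is therefore a solution, and it satisfies $\RT{c/2}$.

Finally, \eqref{stab} follows from Proposition~\ref{P.stab} with $\kappa=0$ and $G=0$, together with Lemma~\ref{L.diff}(ii). It implies uniqueness.\qed

\begin{proof}[Proof of Corollary~\ref{C.multi}]
Let $\zeta_0$ interpolate the $f_i$ linearly in $r$ on $[r_1,r_n]$. Set $\zeta_0=e^{-\lambda(r-r_n)\Lambda}f_n$ for $r>r_n$ and $\zeta_0=e^{-\lambda(r_1-r)\Lambda}f_1$ for $r<r_1$. For $\lambda>0$ small in terms of $M$, we have $|\de_r\zeta_0|\le1/2$ outside $[r_1,r_n]$, and $\cN(\zeta_0)\le C(M)$. Apply Theorem~\ref{T.wp} with the step profile, and then \eqref{trace}.
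\end{proof}

\section{Convergence}\label{S.cv}
We work under the assumptions of Theorem~\ref{T.cv}, and fix $c>0$ such that
\begin{equation}\label{RTc}
\jump\rho+\jump\mu\,\de_tf\le-2c\,|\jump\mu| .
\end{equation}
The \emph{step profile} equals $(\rho^\pm,\mu^\pm)$ for $\pm r>0$. The symbols $O$ and $o$ refer to $\eps\to0$. They are uniform in $t\in[0,T]$, in $\chi^\eps$, and in the initial layer.

We use one result on the Muskat problem, from \cite{NP}. For $\sigma>1+d/2$, a solution to \eqref{Muskat} in $C_tH^\sigma\cap L^2_tH^{\sigma+1/2}$ which satisfies \eqref{RTM} is determined, in this class, by its initial value.

\subsection{Relabeling}
For a layer $g$, and for the interface $f$, define
\[
\Ext g=\begin{cases}g&\text{if }|r|\le\eps,\\ e^{-\lambda(|r|-\eps)\Lambda}g(\cdot,\pm\eps)&\text{if }\pm r\ge\eps,\end{cases}
\qquad\qquad\Ext f=e^{-\lambda|r|\Lambda}f .
\]
By Plancherel's formula, on each half-space $\pm r>\eps$,
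\begin{equation}\label{ext}
\|\Ext g\|_{H^{k,1}}\le C(\lambda)\|g(\cdot,\pm\eps)\|_{H^{k-1/2}},\qquad|\de_r\Ext g|_m\le\lambda\|g(\cdot,\pm\eps)\|_{H^{m+1}} .
\end{equation}
Let $A=\sup_t\|f(t)\|_{H^s}$. We fix $\lambda>0$ so small that $|\de_r\Ext g|\le1/2$ on these half-spaces whenever $\|g(\cdot,\pm\eps)\|_{H^{s_0}}\le A+1$.

Let $\cT_f(t)$ be the trace at $r=0$ of the vector $\cT$ associated with $\Ext f(t)$ and the step profile. By \eqref{Muskat}, its first component is $\de_tf$. By \eqref{Tbound} it is bounded in $H^{m+1}$.

We say that a family of layers $g^\eps$ is \emph{$b$-adapted to $f(t)$} if
\begin{gather*}
\esssup_{|r|\le\eps}\|\de_rg^\eps\|_{H^m}+\|(1+\de_rg^\eps)^{-1}\|_{L^\infty}\le b,\qquad\|g^\eps(\cdot,0)-f(t)\|_{H^{1/2}}=O(\eps),\\
\|g^\eps\|_{H^{s,1}(|r|<\eps)}+\sup_{|r|\le\eps}\|g^\eps(\cdot,r)\|_{H^{s-1/2}}=O(1).
\end{gather*}
By Section~\ref{S.iso}, the values of $U$ and $\cT$ on the leaves $|r|\le\eps$ do not depend on the foliation chosen outside the layer.

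\begin{lemma}\label{L.relabel}
There is $N_f$, depending only on $A$ and $d$, such that $\cN(\Ext f(t))\le N_f$ and the following holds. If $g^\eps$ is $b$-adapted to $f(t)$, then for $\eps$ small enough
\[
\cN(\Ext g^\eps)\le N_f+b,\qquad\|\Ext g^\eps\|_{H^{s,1}}=O(1).
\]
Moreover, the vector $\cT^\eps$ associated with $\Ext g^\eps$ and the profile \eqref{profeps} satisfies
\begin{equation}\label{Tconv}
\sup_{|r|\le\eps}\|\cT^\eps(\cdot,r)-\cT_f(t)\|_{H^{m+1}}=o(1).
\end{equation}
\end{lemma}
\begin{proof}
Uniformly for $|r|\le\eps$, the difference $g^\eps(\cdot,r)-f(t)$ is $O(\eps)$ in $H^{1/2}$ and $O(1)$ in $H^{s-1/2}$. Hence it is $o(1)$ in $H^{s_0}$. Also, $\de_rg^\eps$ is $O(\eps^{1/2})$ in $L^2(-\eps,\eps;H^m)$ and $O(1)$ in $L^2(-\eps,\eps;H^{s-1})$. Hence it is $o(1)$ in $L^2(-\eps,\eps;H^{s_0-1})$. So the layer contributes $o(1)$ to $\|\Ext g^\eps\|_{H^{s_0,1}}$, and the bounds on the extensions follow from \eqref{ext}.

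Next, $\|\Ext g^\eps-\Ext f(t)\|_{H^{1,1}}=O(\eps^{1/2})$. Inside the layer this holds because both functions and their gradients are bounded in $L^\infty_rL^2_x$. Outside, it follows from \eqref{ext} applied to $g^\eps(\cdot,\pm\eps)-e^{-\lambda\eps\Lambda}f(t)$, which is $O(\eps)$ in $H^{1/2}$. The two profiles differ by $O(\eps^{1/2})$ in $L^2$.

By \eqref{holder}, the two vectors $\cT$ differ by $o(1)$ in $L^\infty_rH^{m+1}_x$. By \eqref{Tbound}, they are uniformly $\frac12$-H\"older in $r$ with values in $H^{m+1}$. This proves \eqref{Tconv}.
\end{proof}

\subsection{Consistency}
Let $\zeta$ be a solution for the profile \eqref{profeps}. For a function $\phi$, set $\phi^\flat(x,r)=\phi(x,r\pm\eps)$ for $\pm r>0$. Set
\[
(J,Q,S)=\int_{-\eps}^\eps(\de_r\zeta,\;q,\;\de_r\Pi)\,dr,\qquad\omega(r)=e^{-r}\mathbf 1_{r>0},
\]
and define
\begin{equation}\label{collapse}
\tilde\zeta=\zeta^\flat-\omega J,\qquad\tilde q=q^\flat+\omega Q,\qquad\tilde W=W^\flat+\omega\,\nabla\cdot Q,\qquad\tilde\Pi=\Pi^\flat-\omega S .
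\end{equation}

\begin{lemma}\label{L.cons}
Assume that $\cN(\zeta(t))\le N$. For $\eps$ small in terms of $N$, the functions \eqref{collapse} satisfy $\tilde h>0$, the bound \eqref{tildebound} with a constant $C(N)$, and $\de_t\tilde\zeta=\tilde W$. They satisfy \eqref{approxDarcy} for the step profile, with $\|F\|_1\lesssim\eps$.
\end{lemma}
\begin{proof}
By \eqref{Ubound}, $(J,Q,S)$ is $O(\eps)$ in $H^m$ and $O(1)$ in $H^{m+2}$. The jumps of $\zeta^\flat$, $W^\flat$ and $\Pi^\flat$ at $r=0$ are $J$, $-\nabla\cdot Q$ and $S$. Hence $\tilde\zeta$, $\tilde W$ and $\tilde\Pi$ have no jump, and their $r$-derivatives can be computed separately on each half-space. The positivity of $\tilde h$ and \eqref{tildebound} follow.

Since $\omega'=-\omega$ for $r>0$, we have $\Div\tilde Z=0$. Since $\de_tJ=-\nabla\cdot Q$, we have $\de_t\tilde\zeta=\tilde W$.

On each half-space, $(\zeta^\flat,Z^\flat,\Pi^\flat)$ satisfies Darcy's law for the step profile exactly. The corrections to $D\zeta^\flat$, $Z^\flat$ and $D\Pi^\flat$ are $\omega$ times $J$, $Q$, $S$ or their first derivatives. As $m\ge2$, they are $O(\eps)$ in $L^2_rH^1_x$. All factors are bounded together with their horizontal gradients, so $\|F\|_1\lesssim\eps$.
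\end{proof}

\subsection{Strong convergence; proof of Theorem~\ref{T.cv}}
We fix the following constants, which depend only on $f$, $K$ and $M$:
\[
V=\Gamma\Big(1+\sup_{t}\|\cT_f(t)\|_{H^{m+1}}\Big),\qquad b=(1+2M)e^{C_dVT},\qquad N_0=N_f+b .
\]
Let $\tau$ and $N_1$ be the time and the bound given by Theorem~\ref{T.wp} for $N_0$ and $c$. Set $t_k=\min(k\tau,T)$. We prove the following statement by induction on $k$.

\smallskip
\emph{For $\eps$ small enough, the layer $\zeta^\eps$ exists on $[0,t_k]$. On this interval it is $b$-adapted to $f(t)$, and $\|u^\eps(t,\cdot,r)\|_{H^{m+1}}\le V$ for almost every $|r|\le\eps$.}
\smallskip

For $k=0$, adaptedness follows from the assumptions, and the bound on $u^\eps$ from \eqref{Tconv} and \eqref{Tbound}. Assume the statement for some $k$, and let $g^\eps$ be the layer at time $t_k$.

\emph{Step 1: extension.} By Lemma~\ref{L.relabel}, $\cN(\Ext g^\eps)\le N_0$ and $|W^\eps-\de_tf(t_k)|\le c$ in the layer, for $\eps$ small. By \eqref{RTc}, $\Ext g^\eps$ satisfies $\RT c$ for the profile \eqref{profeps}. Theorem~\ref{T.wp} gives a solution $\zeta^\eps$ on $[t_k,t_{k+1}]$ starting from $\Ext g^\eps$, with
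\[
\cN(\zeta^\eps)\le N_1,\qquad\|\zeta^\eps\|_{H^{s,1}}=O(1).
\]
Relabeling does not change the Eulerian fields, so this continues our solution to \eqref{IPM}.

Theorem~\ref{T.wp} also gives a solution $\zeta^0$ on $[t_k,t_{k+1}]$ for the step profile, starting from $\Ext f(t_k)$. Its trace at $r=0$ solves \eqref{Muskat}, satisfies \eqref{RTM}, and lies in $C_tH^{s_0-1}$ by \eqref{trace} and interpolation. By uniqueness for the Muskat problem, $\zeta^0(t,\cdot,0)=f(t)$.

\emph{Step 2: comparison.} Let $\tilde\zeta$ be obtained from $\zeta^\eps$ by \eqref{collapse}. For $\pm r>0$,
\[
\tilde\zeta(t_k)-\zeta^0(t_k)=e^{-\lambda|r|\Lambda}\big(g^\eps(\cdot,\pm\eps)-f(t_k)\big)-\omega J,
\]
which is $O(\eps)$ in $H^{1,1}$. Lemma~\ref{L.cons} and Proposition~\ref{P.stab}, applied with the reference solution $\zeta^0$, give
\[
\sup_{[t_k,t_{k+1}]}\|\tilde\zeta-\zeta^0\|_{H^{1,1}}=O(\eps).
\]
We have $\tilde\zeta(t,\cdot,0)=\zeta^\eps(t,\cdot,-\eps)$ and $|\de_r\zeta^\eps|_m\le N_1$. By \eqref{trace},
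\[
\sup_{|r|\le\eps}\|\zeta^\eps(t,\cdot,r)-f(t)\|_{H^{1/2}}=O(\eps).
\]
Thus the layer is $N_1$-adapted to $f(t)$ on $[t_k,t_{k+1}]$.

\emph{Step 3: recovering the constant $b$.} Apply \eqref{Tconv} to this $N_1$-adapted family, and then the second inequality in \eqref{Tbound}. For $\eps$ small, we obtain $\|u^\eps\|_{H^{m+1}}\le V$ in the layer on $[t_k,t_{k+1}]$. By the induction hypothesis, this bound holds on all of $[0,t_{k+1}]$.

Inside the layer, \eqref{heq} is unaffected by the relabelings. We may therefore apply \eqref{hest} from time $0$, and we get
\[
\esssup_{|r|\le\eps}\|\de_r\zeta^\eps\|_{H^m}+\|1/h^\eps\|_{L^\infty(|r|\le\eps)}\le(1+2M)e^{C_dVT}=b .
\]
This closes the induction.

The number of steps is finite and does not depend on $\eps$, so the estimates of Theorem~\ref{T.cv} follow. For its last assertion, recall from the proof of Corollary~\ref{C.ell} that $\de_r\cT$ and $\nabla U$ are bounded. By \eqref{Uformula}, $|\de_rU^\eps|\le C(1+|(\chi^\eps)'|)$. It remains to note that the change of variables $(x,r)\mapsto(x,z)$ is uniformly bi-Lipschitz.\qed

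\begin{remark}\label{R.smooth}
Assume that $\chi^\eps\in C^\infty(\R)$ and $\zeta_0^\eps\in C^\infty([-\eps,\eps];H^\infty)$. Then the solution is smooth in space. Indeed, \eqref{persist} and \eqref{ext} propagate every $H^{k,1}$ norm. By \eqref{Uformula} and \eqref{heq}, $U$ and $h-1$ then belong to $L^\infty_rH^\infty_x$ in the layer. If they have $j$ derivatives in $r$ in this space, so does
\[
\de_r\cT=\big(-\nabla\cdot(hu),\;-\nabla(\um hw+\ur\,\de_r\zeta),\;\nabla h\big).
\]
Hence $U$ has $j+1$ derivatives by \eqref{Uformula}, and so has $h$ by \eqref{heq}. Since $\chi^\eps$ is flat at $r=\pm\eps$, the fields $\rho^\eps$ and $\mu^\eps$ are smooth on $\R^{d+1}$. So is $U^\eps$, by elliptic regularity.
\end{remark}

\appendix
\section{Trace, product and commutator estimates}
Integrating $\de_r\|\phi(\cdot,r)\|^2_{H^\sigma}$ in $r$ gives
\begin{equation}\label{trace}
|\phi|_k^2\le2\|\phi\|_k\|\de_r\phi\|_k,\qquad|\phi|_{k-1/2}^2\le2\|\phi\|_k\|\de_r\phi\|_{k-1}.
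\end{equation}
The next inequalities are the classical Sobolev and Moser estimates on $\R^d$ (see \cite[Chapter~13]{Taylor}), applied for each $r$ and then integrated. Let $\Phi$ be smooth on a neighborhood of a compact convex set containing $0$ and the values of $a$, with $\Phi(0)=0$. For $|\beta|+|\gamma|\le k$,
\begin{equation}\label{Moser}
\|\de^\beta a\,\de^\gamma b\|_0\lesssim\|a\|_{L^\infty}\|b\|_k+\|a\|_k\|b\|_{L^\infty},\qquad
\|\Phi(a)\|_k\lesssim\|a\|_k,\qquad|\Phi(a)|_k\lesssim|a|_k .
\end{equation}
By the Leibniz rule, for $1\le|\alpha|\le k$,
\begin{equation}\label{comm}
\begin{aligned}
\|[\de^\alpha,a]b\|_0&\lesssim\|\nabla a\|_{L^\infty}\|b\|_{k-1}+\|\nabla a\|_{k-1}\|b\|_{L^\infty},\\
\|[\de^\alpha;a,b]\|_0&\lesssim\|\nabla a\|_{L^\infty}\|b\|_{k-1}+\|a\|_{k-1}\|\nabla b\|_{L^\infty}.
\end{aligned}
\end{equation}
Finally, since $m>1+d/2$, for $0\le j\le m$ and $1\le|\alpha|\le m$,
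\begin{equation}\label{low}
|ab|_j\lesssim|a|_m|b|_j,\qquad\|[\de^\alpha,a]b\|_0\lesssim|\nabla a|_{m-1}\|b\|_{|\alpha|-1}.
\end{equation}

\end{document}
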